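\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\nabla\times}
\numberwithin{equation}{section}

\title[The $3/4$ law for the Faddeev energy]{The $3/4$ law and minimizers of large charge for the Faddeev energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E_Q$ be the infimum of the Faddeev energy over maps $\R^3\to S^2$ of Hopf charge $Q$. It is known that $E_Q$ is comparable to $|Q|^{3/4}$ and is attained for infinitely many $Q$. We prove that $E_Q/|Q|^{3/4}$ converges as $|Q|\to\infty$. The limit is the best constant in a helicity inequality whose integrand is the ground state energy density of the planar model. This constant is attained and is strictly larger than Ward's constant. We also show that a small change of a large charge costs much less energy than a separate knot. It follows that every integer lies within a universal distance of a charge for which $E_Q$ is attained.
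\end{abstract}

\maketitle

\section{Introduction}

Inequalities between an energy and a topological invariant are basic to the theory of solitons. For knotted solitons the classical example is due to Vakulenko and Kapitanskii \cite{VK}. Given $u:\R^3\to S^2$, let
$$
B_u:=\big(u\cdot(\partial_2u\times\partial_3u),\ u\cdot(\partial_3u\times\partial_1u),\ u\cdot(\partial_1u\times\partial_2u)\big)
$$
be the vector field which represents the pull-back of the area form. The {\em Faddeev energy} \cite{FN} is
$$
E(u):=\int_{\R^3}e(u)\,dx,\qquad e(u):=|\nabla u|^2+|B_u|^2,
$$
and we put $X:=\{u\in H^1_{loc}(\R^3,S^2):E(u)<\infty\}$. For $u\in X$ the field $B_u$ is divergence-free, and the {\em Hopf charge}
$$
Q(u):=\frac1{16\pi^2}\int_{\R^3}A\cdot B_u\,dx,\qquad\text{where }A\in H^1(\R^3,\R^3),\ \curl A=B_u,
$$
is an integer, see \cite{LY1,HLY}. Let $E_Q:=\inf\{E(u):u\in X,\ Q(u)=Q\}$. A reflection shows that $E_{-Q}=E_Q$. There are constants $c,C>0$ such that
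\begin{equation}\label{eq:law}
c|Q|^{3/4}\le E_Q\le C|Q|^{3/4}\quad\text{for all }Q\in\Z.
\end{equation}
The lower bound was found in \cite{VK} and the upper bound by Lin and Yang \cite{LY1}.

Let $\cS$ be the set of those $Q$ for which $E_Q$ is attained. A minimizing sequence may break up into pieces which move apart. Lin and Yang \cite{LY1} proved that for each $Q\ne0$ there are $k\ge1$ and $Q_1,\dots,Q_k\in\cS\setminus\{0\}$ with
\begin{equation}\label{eq:split}
Q=Q_1+\dots+Q_k,\qquad E_{Q_1}+\dots+E_{Q_k}\le E_Q.
\end{equation}
As $E_Q$ grows sublinearly, they concluded that $\cS$ is infinite. Later they showed that $\pm1\in\cS$ \cite{LY2}. An argument of this kind had been used by Rivi\`ere \cite{Riv} for the $3$-energy of maps $S^3\to S^2$. It also gives infinitely many minimizers in higher dimensions \cite{HLY} and in a model of frustrated magnets \cite{BM}.

Two questions remain after these results. The first is whether \eqref{eq:law} is an asymptotic law, that is, whether $E_Q/|Q|^{3/4}$ has a limit, and if so, which one. The second is whether $\cS=\Z$. Computations at small and moderate charges \cite{BS,Sut} suggest a positive answer to both. However, \eqref{eq:law} and \eqref{eq:split} by themselves allow the quotient to oscillate and the gaps in $\cS$ to be unbounded.

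Ward \cite{Ward} conjectured that one may take $c=32\sqrt2\,\pi^2$ in \eqref{eq:law}. This is now a consequence of the sharp curl-Sobolev inequality of Wang and Zhang \cite{WZ}, see \eqref{eq:WZ} below. For the related problem of unit charge on $S^3$ we refer to \cite{GLZ,WZ}.

In this paper we answer the first question completely and the second one up to a bounded error.

To describe the limit we need the planar model. Fix $\nn:=(0,0,1)$. By a {\em pattern} we mean a map $f\in H^1(D,S^2)$, defined on a square $D\subset\R^2$ of any size, such that $f=\nn$ on $\partial D$ and $J_f:=f\cdot(\partial_1f\times\partial_2f)\in L^2(D)$. Its mean flux and mean energy are
$$
t(f):=\frac1{|D|}\int_DJ_f\,dx,\qquad\cE(f):=\frac1{|D|}\int_D\big(|\nabla f|^2+J_f^2\big)\,dx,
$$
and we set
$$
w(t):=\inf\{\cE(f):f\text{ is a pattern and }t(f)=t\},\qquad t\in\R.
$$
Next, let
$$
\cV:=\{b\in L^1(\R^3,\R^3)\cap L^2(\R^3,\R^3):\operatorname{div}b=0\}.
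$$
For $b\in\cV$ put $A_b:=\curl(-\Delta)^{-1}b$ and
$$
H(b):=\frac1{16\pi^2}\int_{\R^3}A_b\cdot b\,dx,\qquad I(b):=\int_{\R^3}w(|b|)\,dx.
$$
Thus $H$ is the normalized helicity and $Q(u)=H(B_u)$. Denote by $\Lambda$ the best constant in the inequality
\begin{equation}\label{eq:Lambda}
I(b)\ge\Lambda|H(b)|^{3/4},\qquad b\in\cV.
\end{equation}

\begin{Th}\label{Th:main1}
(a) $\displaystyle\lim_{|Q|\to\infty}E_Q/|Q|^{3/4}=\Lambda$.\\
(b) There exists $b\in\cV$ such that $H(b)=1$ and $I(b)=\Lambda$.\\
(c) $\Lambda>32\sqrt2\,\pi^2$. Hence Ward's bound is not asymptotically sharp.
\end{Th}

The proof rests on the following picture. A knot of charge $Q$ occupies a region of diameter of order $|Q|^{1/4}$, filled with flux tubes whose width is of order one. To leading order the charge depends only on the locally averaged field, and the energy only on the pattern seen in a plane orthogonal to that field. For the Ginzburg--Landau functional, a reduction of the bulk energy to two dimensions appears in \cite{FK} and a mean field limit of vortex lines in \cite{BJOS}.

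Our second result says that the loss of compactness in \eqref{eq:split} is bounded independently of the charge.

\begin{Th}\label{Th:main2}
There is an integer $K$ with the following property. If integers $Q,Q_1,\dots,Q_k$ satisfy \eqref{eq:split} and $|Q_1|\ge\dots\ge|Q_k|$, then
$$
|Q_2|+\dots+|Q_k|\le K.
$$
\end{Th}

Applying this to the decomposition of Lin and Yang we get:

\begin{Cor}\label{Cor}
For every $Q\in\Z$ there is $Q'\in\cS$ with $|Q-Q'|\le K$. In particular, among any $2K+1$ consecutive charges at least one carries a minimizer.
\end{Cor}

This falls short of $\cS=\Z$. We do not prove that one can take $K=0$, even for large $|Q|$, and our argument gives no numerical value of $K$.

Theorem \ref{Th:main1}(a) prevents a knot from splitting into two parts of comparable size. To prevent it from emitting a much smaller part we use the following estimate, which is also needed for Theorem \ref{Th:main1}(a).

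\begin{Th}\label{Th:main3}
There is $C>0$ such that if $N\ge1$ and $Q,Q'\in[N,2N]$ are integers, then
$$
|E_Q-E_{Q'}|\le C\big(|Q-Q'|^{1/2}+N^{-1/4}|Q-Q'|\big).
$$
\end{Th}

Adding a distant knot would only give the bound $C|Q-Q'|^{3/4}$. Instead we thread a thin flux ring of radius $\rho$ through the given knot. It costs energy of order $\rho$ and links a flux of order $\rho^2$. Since helicity measures the linking of flux tubes \cite{Mof}, the charge changes by an amount of order $\rho^2$. Room for the ring is made by the opening technique of Brezis and Li \cite{BL}. None of our arguments requires regularity of minimizers or density of smooth maps in $X$.

Section \ref{sec:setting} contains the properties of $H$ and $w$ that we need. Theorem \ref{Th:main3} is proved in Section \ref{sec:charge}, Theorem \ref{Th:main1} in Section \ref{sec:limit} and Theorem \ref{Th:main2} in Section \ref{sec:gaps}. Elementary extension and approximation lemmas are placed in two appendices.

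\section{Functional setting and preliminaries}\label{sec:setting}

We write $|\cdot|_q$ for the $L^q$-norm. Unless stated otherwise, $c$ and $C$ are positive absolute constants which may change from line to line.

For $b\in\cV$ we have $A_b\in H^1(\R^3,\R^3)$, $\curl A_b=b$, $\operatorname{div}A_b=0$ and
\begin{equation}\label{eq:A}
|\nabla A_b|_2=|b|_2,\qquad|A_b|_2\le C|b|_{6/5},\qquad|A_b|_3\le C|b|_{3/2}.
\end{equation}
The form $H(b,b'):=(16\pi^2)^{-1}\int A_b\cdot b'\,dx$ is symmetric. Integrating by parts one sees that in its definition $A_b$ may be replaced by any $A\in H^1(\R^3,\R^3)$ with $\curl A=b$. By \eqref{eq:A},
\begin{equation}\label{eq:H}
|H(b,b')|\le C|b|_{3/2}|b'|_{3/2}.
\end{equation}
Recall also that an integrable divergence-free field has zero integral, and that
\begin{equation}\label{eq:scale}
H(b(\cdot/L))=L^4H(b),\qquad I(b(\cdot/L))=L^3I(b)\quad\text{for }L>0.
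\end{equation}
If $u\in X$, then $2|B_u|\le|\nabla u|^2$. Hence $B_u\in\cV$ and $|B_u|_{3/2}\le E(u)^{2/3}$.

\begin{Lem}\label{lem:open}
Let $u\in X$ and let $\Psi:\R^3\to\R^3$ be a Lipschitz map which is the identity outside a bounded set. For a.e. $y\in\R^3$ the map $v:=u(y+\Psi(\cdot))$ belongs to $X$ and
$$
e(v)(x)\le C\,e(u)(y+\Psi(x))\quad\text{for a.e. }x,
$$
where $C$ depends only on the Lipschitz constant of $\Psi$.
\end{Lem}

\begin{proof}
Take smooth maps $u_k:\R^3\to\R^3$ converging to $u$ in $H^1_{loc}$. Integrating first in $y$ we see that
$$
\big(|u_k-u|^2+|\nabla u_k-\nabla u|^2\big)(y+\Psi(x))\to0\quad\text{in }L^1_{loc}(\R^3\times\R^3).
$$
So for a.e. $y$ we have $v\in H^1_{loc}(\R^3,S^2)$ and the chain rule holds. This gives the inequality. Its right-hand side is locally integrable in $x$ for a.e. $y$, again by Fubini's theorem.
\end{proof}

The same argument applies to restrictions. On almost every translate of a given circle, square or boundary of a square, $u$ is of class $H^1$ and has the expected derivatives and traces.

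\begin{Lem}\label{lem:w}
The function $w$ is even and convex, $w(t)/t\to2$ as $t\to0^+$, and
\begin{equation}\label{eq:w}
2|t|+t^2\le w(t)\le C(|t|+t^2).
\end{equation}
\end{Lem}

\begin{proof}
Evenness follows by reflection, and $w(0)=0$. The lower bound follows from $|\nabla f|^2\ge2|J_f|$ and Jensen's inequality. If $t(f)>0$ and $t>0$, then $f$ has exactly one dilation with mean flux $t$. The mean energy of this dilation is $\alpha_ft+\beta_ft^2$, where
$$
\alpha_f=\frac{\int_D|\nabla f|^2\,dx}{\int_DJ_f\,dx},\qquad\beta_f=\frac{|D|\int_DJ_f^2\,dx}{(\int_DJ_f\,dx)^2}.
$$
Therefore $w(t)/t=\inf_f(\alpha_f+\beta_ft)$ is finite and concave on $(0,\infty)$. The upper bound and the continuity of $w$ follow. Smooth patterns of degree one can have Dirichlet integral arbitrarily close to $8\pi$, see e.g. \cite{BC}. So $\inf_f\alpha_f=2$, and this is the limit of $w(t)/t$.

Let $f_1,f_2$ be patterns and $0<\theta<1$. Divide a large square into two rectangles with area fractions $\theta$ and $1-\theta$. Pack them with translates of $f_1$ and $f_2$ respectively, and assign the value $\nn$ to the remaining strips of bounded width. As the square grows, the mean flux and the mean energy of this pattern tend to $\theta t(f_1)+(1-\theta)t(f_2)$ and $\theta\cE(f_1)+(1-\theta)\cE(f_2)$. Since $w$ is continuous, it is convex.
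\end{proof}

It follows that $w$ is increasing on $[0,\infty)$ and
\begin{equation}\label{eq:wlip}
|w(s)-w(t)|\le C(1+|s|+|t|)|s-t|.
\end{equation}
By \eqref{eq:H} and \eqref{eq:w}, $0<\Lambda<\infty$. In the next lemma the boundary condition is removed at the price of a boundary term.

\begin{Lem}\label{lem:planar}
Suppose $p,q\ge0$ and $w(t)\ge pt-q$ for all $t\in\R$. Let $D$ be a square of side $\ell\ge1$ and let $f\in H^1(D,S^2)$ have $J_f\in L^2(D)$ and trace $\gamma\in H^1(\partial D,S^2)$. Then
$$
p\int_DJ_f\,dx-q\ell^2\le\int_D\big(|\nabla f|^2+J_f^2\big)\,dx+C(1+p+q)\int_{\partial D}(1+|\gamma'|^2)\,ds.
$$
\end{Lem}

\begin{proof}
Let $D'$ be the concentric square of side $\ell+2$. The collar between $\partial D$ and $\partial D'$ is bi-Lipschitz equivalent to $\partial D\times[0,1]$, uniformly in $\ell$. By Lemma \ref{lem:loop}, $f$ extends to a pattern on $D'$ whose energy in the collar is at most $C\int_{\partial D}(1+|\gamma'|^2)\,ds$. The area of the collar and the integral of $|J_f|$ over it obey the same bound. Now multiply the inequality $p\,t(f)-q\le\cE(f)$ for the extended map by $|D'|$.
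\end{proof}

\section{Changing the charge}\label{sec:charge}

We begin with a step of length one.

\begin{Lem}\label{lem:unit}
$|E_{Q+1}-E_Q|\le C$ for all $Q\in\Z$.
\end{Lem}

\begin{proof}
Let $u\in X$ have charge $Q$. Fix a Lipschitz map $\Psi$ such that $\Psi(x)=0$ for $|x|\le1$ and $\Psi(x)=x$ for $|x|\ge2$. The function
$$
y\mapsto\int_{|x|<2}\big(e(u)(y+x)+e(u)(y+\Psi(x))\big)\,dx
$$
is integrable on $\R^3$, so we can choose $y$ in Lemma \ref{lem:open} at which it is as small as we wish. Then $v:=u(y+\Psi(\cdot))$ satisfies $E(v)\le E(u)+1$ and, by \eqref{eq:H}, $|Q(v)-Q|<1$. So $Q(v)=Q$.

Fix smooth maps $v^\pm$ of charge $\pm1$ which are constant for $|x|\ge1/2$. After a rotation of $S^2$ this constant equals the value of $v$ in the unit ball. Replacing $v$ by $v^\pm$ there adds $B_{v^\pm}$ to $B_v$ and $E(v^\pm)$ to the energy. The potential of $B_v$ is a gradient in the unit ball, hence $H(B_v,B_{v^\pm})=0$ and the new charge is $Q\pm1$. Thus $E_{Q\pm1}\le E_Q+C$.
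\end{proof}

The main point is that a step of length $\rho^2$ costs only $C\rho$.

\begin{Lem}\label{lem:ring}
There are $\delta_0>0$ and $\rho_0,C_0>1$ such that whenever $Q\ge1$, $\rho_0\le\rho\le\delta_0Q^{1/4}$ and $\sigma\in\{-1,1\}$, one can find an integer $k$ with
$$
\rho^2\le k\le C_0\rho^2\quad\text{and}\quad E_{Q+\sigma k}\le E_Q+C_0\rho.
$$
\end{Lem}

\begin{proof}
Choose $u\in X$ with $Q(u)=Q$ and $E(u)\le E_Q+1$. Write $E:=E(u)$, $B:=B_u$ and $A:=A_B$. By \eqref{eq:law}, $cQ^{3/4}\le E\le CQ^{3/4}$. We may assume $\rho\ge10$.

First we describe the ring. Let
$$
\zeta(x):=\Big(\sqrt{x_1^2+x_2^2}-\rho,\ x_3\Big),\qquad\Gamma:=\{\zeta=0\},\qquad T_r:=\{|\zeta|<r\}.
$$
Let $(r,\vartheta)$ be the polar coordinates of $\zeta$ and put $\Theta(r):=\pi\max\{1-r,0\}$. For an integer $n\ne0$ define
$$
v_n:=\big(\sin\Theta(r)\cos n\vartheta,\ \sin\Theta(r)\sin n\vartheta,\ \cos\Theta(r)\big).
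$$
Then $|\nabla v_n|\le C|n|$, $v_n=\nn$ outside $T_1$, and $B_{v_n}=n\beta$. Here $\beta=j(\zeta)e_\varphi$, where $e_\varphi$ is the azimuthal unit vector and $j=\pi r^{-1}\sin\Theta(r)$ is bounded, nonnegative and has integral $4\pi$ over the plane.

\medskip

{\em Claim 1. After a cyclic permutation of the coordinates, the set
$$
Y:=\big\{y\in\R^3:c\rho^2\le|H(B(y+\cdot),\beta)|\le C\rho^2\big\}
$$
has measure at least $cE$, provided $\delta_0$ is small.}

The level sets of $\zeta$ in $T_1$ are horizontal circles with radii between $\rho-1$ and $\rho+1$. We apply Stokes' formula to the discs they bound and integrate against $j\,d\zeta$. This gives, for a.e. $y$,
$$
H(B(y+\cdot),\beta)=\mu\,m_3(y),\qquad m_3(y):=\int B_3(y+x)\,d\kappa_3(x),
$$
where $c\rho^2\le\mu\le C\rho^2$ and $\kappa_3$ is a probability measure supported in $\{|x|\le2\rho\}$. Define $\kappa_1,\kappa_2$ and $m_1,m_2$ in the same way, using rings around the other two axes, and let $m:=(m_1,m_2,m_3)$. Since $|A(\cdot-x)-A|_2\le|x|\,|B|_2$, we have
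$$
\Big|\int_{\R^3}A\cdot m\,dy-\int_{\R^3}A\cdot B\,dy\Big|\le C\rho|B|_2^2\le C\delta_0Q.
$$
The second integral equals $16\pi^2Q$. So for small $\delta_0$, \eqref{eq:A} yields
$$
cE^{4/3}\le Q\le\int_{\R^3}A\cdot m\,dy\le CE^{2/3}|m|_{3/2}.
$$
Hence one of the components, say $m_3$, satisfies $\int|m_3|^{3/2}\,dy\ge c_1E$ with an absolute constant $c_1\in(0,1)$. By Jensen's inequality, $\int(|m_3|+|m_3|^2)\,dy\le E$. Put $\theta:=c_1^2/4$. The set where $|m_3|<\theta$ or $|m_3|>1/\theta$ contributes at most $\theta^{1/2}E=c_1E/2$ to $\int|m_3|^{3/2}\,dy$. So its complement has measure at least $\theta^{3/2}c_1E/2$, and Claim 1 follows.

\medskip

{\em Claim 2. After a translation of $u$ we have $0\in Y$, and there is $u_0\in X$ such that $u_0=u$ outside $T_3$, $u_0=\nn$ in $T_1$, $E(u_0)\le E+C\rho$, and $\eta:=B_{u_0}-B$ satisfies}
\begin{equation}\label{eq:eta}
|\eta|_{3/2}\le C\rho^{2/3},\qquad|H(B,\eta)|\le C\rho^2.
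\end{equation}

Let $\Psi$ be the identity outside $T_3$. In $T_3$ let it preserve $\vartheta$ and the azimuth and replace $r$ by $3\max\{r-2,0\}$. Its Lipschitz constant is bounded independently of $\rho$, and on $T_2$ it is the projection onto $\Gamma$. Set
$$
G(y):=\int_{T_3}\Big(e(u)(y+x)+e(u)(y+\Psi(x))+\rho^{-2}|A(y+x)-A(y)|^2\Big)\,dx.
$$
As $|T_3|\le C\rho$, integrating first in $y$ we get $\int G\,dy\le C\rho E$. By Claim 1, $G\le C\rho$ on a subset of $Y$ of positive measure. We pick a point of this subset to which Lemma \ref{lem:open} and the remark after it apply, and we move this point to the origin.

Now $u\circ\Psi\in X$, and its energy in $T_3$ is at most $C\rho$. In $T_2$ it equals $\gamma(s)$, where $\gamma:=u|_\Gamma$, $s$ is the arc length coordinate of the nearest point of $\Gamma$, and $\int_\Gamma|\gamma'|^2\,ds\le C\rho$. With $\hat\gamma$ from Lemma \ref{lem:loop}, define
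$$
u_0:=u\circ\Psi\ \text{ outside }T_2,\qquad u_0:=\hat\gamma(s,r-1)\ \text{ in }T_2\setminus T_1,\qquad u_0:=\nn\ \text{ in }T_1.
$$
In $T_2\setminus T_1$ we have $e(u_0)\le C(1+|\gamma'(s)|^2)$. Hence both $u$ and $u_0$ have energy at most $C\rho$ in $T_3$. So $|\eta|_2\le C\rho^{1/2}$, and the first bound in \eqref{eq:eta} follows from H\"older's inequality. Since $\eta\in\cV$ has zero integral,
$$
16\pi^2|H(B,\eta)|=\Big|\int_{T_3}(A-A(0))\cdot\eta\,dx\Big|\le\rho\,G(0)^{1/2}|\eta|_2\le C\rho^2.
$$
This proves Claim 2.

\medskip

Let $u_n$ be equal to $v_n$ in $T_1$ and to $u_0$ elsewhere. Then $u_n\in X$, $E(u_n)\le E+Cn^2\rho$ and $B_{u_n}=B+\eta+n\beta$. Consequently,
$$
Q(u_n)-Q=2nH(B,\beta)+2H(B,\eta)+H(\eta+n\beta).
$$
As $0\in Y$, the modulus of the first term lies between $c|n|\rho^2$ and $C|n|\rho^2$. By \eqref{eq:eta} and \eqref{eq:H}, the other two are bounded by $C\rho^2$ and $Cn^2\rho^{4/3}$. We fix a large absolute value for $|n|$ and then take $\rho_0$ large. Choosing the sign of $n$ so that $\sigma nH(B,\beta)>0$, we obtain the conclusion with $k:=\sigma(Q(u_n)-Q)$.
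\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main3}]
By symmetry it suffices to bound $E_{Q'}-E_Q$ from above. If $\delta_0N^{1/4}<\rho_0$, then $N$ is bounded and Lemma \ref{lem:unit} is enough. Otherwise we move from $Q$ towards $Q'$ in steps. As long as the distance $d$ from the current charge to $Q'$ is at least $C_0\rho_0^2$, we apply Lemma \ref{lem:ring} with
$$
\rho=\min\big\{\delta_0N^{1/4},\ (d/C_0)^{1/2}\big\}.
$$
Since $k\le d$, we never pass $Q'$. There are at most $|Q-Q'|\delta_0^{-2}N^{-1/2}$ steps with $\rho=\delta_0N^{1/4}$, and together they cost at most $CN^{-1/4}|Q-Q'|$. Each of the other steps costs at most $Cd^{1/2}$ and reduces the distance to at most $(1-1/C_0)d$. Their total cost is therefore at most $C|Q-Q'|^{1/2}$. The remaining distance does not exceed $\min\{|Q-Q'|,C_0\rho_0^2\}$ and is covered by Lemma \ref{lem:unit}.
\end{proof}

\section{Proof of Theorem \ref{Th:main1}}\label{sec:limit}

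\begin{proof}[Proof of Theorem \ref{Th:main1}]
(a) We may assume $Q\to+\infty$. The lower and the upper bound are treated in two claims.

\medskip

{\em Claim 1. $\liminf_{Q\to\infty}E_Q/Q^{3/4}\ge\Lambda$.}

Fix small $\delta,\eps>0$ and choose $u\in X$ with $Q(u)=Q$ and $E(u)\le E_Q+1$. Let $R:=\delta Q^{1/4}$ and let $\phi_R$ be the standard mollifier of radius $R$. Put
$$
\widetilde B:=B_u*\phi_R\in\cV,\qquad\widetilde e:=e(u)*\phi_R.
$$
Then $2|\widetilde B|\le\widetilde e$. Since $E(u)\le C\delta^{-3}R^3$ by \eqref{eq:law}, we also have
\begin{equation}\label{eq:moll}
|\widetilde e|_\infty+R|\nabla\widetilde e|_\infty+R|\nabla\widetilde B|_\infty\le C_\delta,
\end{equation}
where $C_\delta$ denotes constants depending only on $\delta$. We shall show that for large $Q$
\begin{equation}\label{eq:pointwise}
w(|\widetilde B|)\le(1+\eps)\widetilde e\quad\text{in }\R^3.
\end{equation}

Fix $x_0$ and write $\widetilde B(x_0)=t_0\nu$ with $t_0\ge0$ and $|\nu|=1$. Let $pt-q$, where $p,q\ge0$, be a supporting line of $w$ at $t_0$. By \eqref{eq:wlip} and \eqref{eq:moll}, $p+q\le C_\delta$. Let $D$ be a square of side $\ell:=R^{1/2}$ with center $0$, orthogonal to $\nu$ and oriented by $\nu$. For a.e. $y$, Lemma \ref{lem:planar} applies to the restriction of $u$ to $y+D$. The Jacobian of this restriction is $B_u\cdot\nu$, and its energy density is at most $e(u)$. We multiply the resulting inequality by $\ell^{-2}\phi_R(x_0-y)$ and integrate in $y$. This gives
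$$
\frac p{\ell^2}\int_{x_0+D}\widetilde B\cdot\nu\,dS-q\le\frac1{\ell^2}\int_{x_0+D}\widetilde e\,dS+\frac{C_\delta}\ell\big(1+|\widetilde e|_\infty\big).
$$
By \eqref{eq:moll}, the two averages differ from the values at $x_0$ by at most $C_\delta\ell/R$. Hence
\begin{equation}\label{eq:almost}
w(t_0)=pt_0-q\le\widetilde e(x_0)+C_\delta R^{-1/2}.
\end{equation}
By Lemma \ref{lem:w} there is $\tau>0$ such that $w(t)\le2(1+\eps)t$ on $[0,\tau]$. If $t_0\le\tau$, then \eqref{eq:pointwise} holds at $x_0$ because $2t_0\le\widetilde e(x_0)$. If $t_0>\tau$, then $\widetilde e(x_0)>2\tau$, and \eqref{eq:pointwise} follows from \eqref{eq:almost} once $C_\delta R^{-1/2}\le2\eps\tau$.

Mollification has little effect on the helicity. Indeed, with $A:=A_{B_u}$,
$$
16\pi^2|H(\widetilde B)-Q|=\Big|\int_{\R^3}(A*\phi_R*\phi_R-A)\cdot B_u\,dx\Big|\le2R|B_u|_2^2\le C\delta Q.
$$
Integrating \eqref{eq:pointwise} and using \eqref{eq:Lambda}, we obtain
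$$
\Lambda(1-C\delta)^{3/4}Q^{3/4}\le I(\widetilde B)\le(1+\eps)(E_Q+1)
$$
for all large $Q$. As $\delta$ and $\eps$ are arbitrary, Claim 1 is proved.

\medskip

{\em Claim 2. Let $A\in\mathcal C_0^\infty(\R^3,\R^3)$ be supported in an open cube $\Omega$, let $b:=\curl A$ and $\eps>0$. For all large $L$ there are $u_L\in X$ such that}
$$
\lim_{L\to\infty}L^{-4}Q(u_L)=H(b),\qquad\limsup_{L\to\infty}L^{-3}E(u_L)\le I(b)+2\eps|\Omega|.
$$

In this proof $M$ denotes constants which may depend on $A$, $\Omega$ and $\eps$ but not on $L$.

{\em Choice of patterns.} For each $t\in(0,|b|_\infty]$ we choose two patterns $f_t,g_t$ on the same square $D_t$ such that $g_t$ is smooth and equals $\nn$ near $\partial D_t$, and
$$
t(f_t)=t(g_t)=t,\qquad|f_t-g_t|\le1/2,\qquad\cE(f_t)\le w(t)+\eps.
$$
For $t<\tau$ we let $f_t=g_t$ be a dilation of one fixed smooth pattern of degree one. Here $\tau>0$ is so small that the energy density of these dilations is everywhere at most $\eps$. For $t\ge\tau$ we use Lemma \ref{lem:tame}. If a pair satisfies the last inequality strictly for some $t$, then its dilations serve for all nearby values. So by compactness we may assume that all the pairs are dilations of finitely many fixed ones.

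Extend $f_t$ and $g_t$ periodically to $\R^2$ and put $f_0=g_0=\nn$. The function $J_{g_t}-t$ has mean zero, so it is the planar curl of a smooth periodic field $\alpha_t$. By scaling, $|\nabla g_t|+|\alpha_t|\le M$.

For $\xi\in\R^3$ with $|\xi|\le|b|_\infty$ choose positively oriented orthonormal coordinates $(x',s)\in\R^2\times\R$ in which $\xi=(0,0,|\xi|)$. Regard $f_{|\xi|}$, $g_{|\xi|}$ and $(\alpha_{|\xi|},0)$ as functions on $\R^3$ independent of $s$, and call them $f_\xi,g_\xi,\alpha_\xi$. Then
\begin{equation}\label{eq:gxi}
B_{g_\xi}=\xi+\curl\alpha_\xi.
\end{equation}

{\em Gluing.} We join these maps by passing to $S^3\subset\mathbb C^2$, where there is no topological obstruction. Let $h:S^3\to S^2$ be the Hopf map and let $\langle\cdot,\cdot\rangle$ be the real scalar product in $\mathbb C^2$. With a suitable orientation convention for $h$, for every Lipschitz map $F$ into $S^3$ and every real vector field $a$ one has
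\begin{equation}\label{eq:hopf}
B_{h\circ F}=\curl\big(2\langle iF,\nabla F\rangle\big),\qquad|2\nabla F-iaF|^2=|\nabla(h\circ F)|^2+\big|2\langle iF,\nabla F\rangle-a\big|^2.
\end{equation}
Put $a(x):=LA(x/L)$, so that $\curl a=b(\cdot/L)$. Divide $\R^3$ into closed cubes of side $\ell:=\lfloor L^{1/2}\rfloor$ with vertices in $\ell\Z^3$, and let $\mathcal P$ be the family of those which meet $L\Omega$. For $P\in\mathcal P$ let $P'$ be the concentric cube of side $\ell-2$ and let $\xi=\xi_P$ be the value of $b(\cdot/L)$ at the center.

On $P$ we have $|\xi-b(\cdot/L)|\le M\ell/L$. The homotopy formula in the Poincar\'e lemma gives a smooth field $a_P$ on $P$ with $\curl a_P=\xi-b(\cdot/L)$ and $|a_P|\le M\ell^2/L\le M$. By \eqref{eq:gxi},
$$
B_{g_\xi}=\curl(a+a_P+\alpha_\xi)\quad\text{in }P.
$$
Choose a smooth $F:P\to S^3$ with $h\circ F=g_\xi$. By \eqref{eq:hopf}, $2\langle iF,\nabla F\rangle$ differs from $a+a_P+\alpha_\xi$ by a gradient. Multiplying $F$ by a phase we make these two fields equal, and then $|2\nabla F-iaF|\le M$.

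We keep this $F$ on each $P'$, and we let $F$ be a fixed constant on all cubes not in $\mathcal P$, where $a=0$. By Lemma \ref{lem:section}, $F$ extends to a Lipschitz map $\R^3\to S^3$ with $|2\nabla F-iaF|\le M$. Let $U_L:=h\circ F$. According to \eqref{eq:hopf}, $|\nabla U_L|\le M$ and $B_{U_L}=\curl(a+a')$ with $|a'|\le M$. Therefore $U_L\in X$ and
\begin{equation}\label{eq:weak}
B_{U_L}(L\,\cdot)\to b\quad\text{in the sense of distributions.}
\end{equation}

{\em Passage from $g_\xi$ to $f_\xi$.} Let $\lambda>2$. For each $P\in\mathcal P$ with $|\xi_P|\ge\tau$, use the coordinates $(x',s)$ belonging to $\xi=\xi_P$. Consider the boxes $Z=D\times[k\lambda,(k+1)\lambda]$ contained in $P'$, where $D$ is a period square and $k\in\Z$. In each of them replace $U_L=g_\xi$ by $z/|z|$, where
$$
z:=(1-\chi(s))g_\xi+\chi(s)f_\xi,\qquad\chi(s):=\min\{1,\operatorname{dist}(s,\lambda\Z)\}.
$$
This does not change the values on $\partial Z$. Since $|z|\ge1/2$ and $|\partial_1f_t\times\partial_2f_t|=|J_{f_t}|$, we have $e(z/|z|)\le M(1+e(f_\xi))$ with $M$ independent of $\lambda$. Moreover, $z=f_\xi$ except on a fraction $2/\lambda$ of $Z$. So we can fix $\lambda$, independently of $L$, such that
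$$
\int_Ze(z/|z|)\,dx\le\big(w(|\xi|)+2\eps\big)|Z|.
$$
Call the resulting map $u_L$. On the cubes $P'$ with $|\xi_P|<\tau$ we have $e(u_L)\le\eps$. The part of $\bigcup\mathcal P$ which lies neither in such a cube nor in a box has measure at most $ML^3/\ell$, and there $e(u_L)\le M$. The bound for $E(u_L)$ now follows from the convergence of Riemann sums.

The replacement in a single box changes $B_{U_L}$ by an element of $\cV$ supported in that box, and this element has zero integral. The boxes have diameter at most $M$, and the $L^1$-norms of the changes add up to at most $ML^3$. Hence \eqref{eq:weak} also holds for $b_L:=B_{u_L}(L\,\cdot)$. The fields $b_L$ are bounded in $L^2$ and supported in a fixed ball. So $b_L\rightharpoonup b$ in $L^2$ and, by \eqref{eq:A} and the Rellich theorem, $A_{b_L}\to A_b$ in $L^2_{loc}$. Thus $L^{-4}Q(u_L)=H(b_L)\to H(b)$, which proves Claim 2.

\medskip

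Suppose $H(b)>0$ in Claim 2 and take $L:=(Q/H(b))^{1/4}$. Then $Q(u_L)/Q\to1$, so Theorem \ref{Th:main3} gives $E_Q\le E(u_L)+o(Q^{3/4})$. Letting $Q\to\infty$ and then $\eps\to0$, we get
$$
\limsup_{Q\to\infty}E_Q/Q^{3/4}\le I(b)/H(b)^{3/4}.
$$
By Lemma \ref{lem:density}, \eqref{eq:H} and \eqref{eq:wlip}, this holds for all $b\in\cV$ with $H(b)>0$. A reflection changes the sign of $H$ and preserves $I$, so the infimum of the right-hand side is $\Lambda$. Together with Claim 1 this proves (a).

\medskip

(b) By \eqref{eq:scale} there are $b_n\in\cV$ with $H(b_n)=1$ and $I(b_n)\to\Lambda$. They are bounded in $L^1\cap L^2$. So the potentials $A_n:=A_{b_n}$ are bounded in $H^1$ and stay away from $0$ in $L^3$. By Lions' lemma \cite[Lemma I.1]{Lions}, after translations and along a subsequence, $A_n\rightharpoonup A\ne0$ in $H^1$ and $A_n\to A$ in $L^2_{loc}$. Then $b:=\curl A\in\cV\setminus\{0\}$ and $A=A_b$.

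Let $\chi_R$ be as in Lemma \ref{lem:density} and put $b_n':=\curl((1-\chi_R)A_n)\in\cV$. Below, $o(1)$ denotes quantities which vanish when first $n\to\infty$ and then $R\to\infty$. We have
$$
H(b_n')=1-\frac1{16\pi^2}\int_{\R^3}(2\chi_R-\chi_R^2)A_n\cdot b_n\,dx=1-H(b)+o(1).
$$
Furthermore, $b_n'=0$ for $|x|<R$ and $|b_n'|\le|b_n|+|\nabla\chi_R||A_n|$. Using \eqref{eq:wlip}, Lemma \ref{lem:density} and the weak lower semicontinuity of convex integrals, we obtain
$$
I(b_n')\le I(b_n)-\int_{|x|<R}w(|b_n|)\,dx+o(1)\le\Lambda-I(b)+o(1).
$$
Now \eqref{eq:Lambda}, applied to $b_n'$ and to $b$, gives
$$
\Lambda\ge I(b)+\Lambda|1-H(b)|^{3/4}\ge\Lambda\big(|H(b)|^{3/4}+|1-H(b)|^{3/4}\big).
$$
Hence $H(b)\in\{0,1\}$. The value $0$ is excluded because $I(b)>0$. So $H(b)=1$ and $I(b)=\Lambda$.

\medskip

(c) By \cite[Theorem 1.1]{WZ}, every smooth $1$-form $\alpha$ on $S^3$ satisfies
$$
\Big(\int_{S^3}|d\alpha|^{3/2}\Big)^{4/3}\ge2(2\pi^2)^{1/3}\int_{S^3}\alpha\wedge d\alpha.
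$$
Both sides are conformally invariant. Using stereographic projection, a reflection and Lemma \ref{lem:density}, we get
\begin{equation}\label{eq:WZ}
\int_{\R^3}|b|^{3/2}\,dx\ge16\pi^2|H(b)|^{3/4},\qquad b\in\cV.
\end{equation}
For $t\ge0$ we have $w(t)\ge2t+t^2\ge2\sqrt2\,t^{3/2}$, and the last inequality is strict unless $t\in\{0,2\}$. Hence $\Lambda\ge32\sqrt2\,\pi^2$.

If equality held, the field $b$ found in (b) would satisfy $|b|\in\{0,2\}$ a.e. and would give equality in \eqref{eq:WZ}. Varying it in the directions $\curl\varphi$ with $\varphi\in\mathcal C_0^\infty(\R^3,\R^3)$, we would obtain $\curl(|b|^{-1/2}b)=b$, that is, $\curl b=\sqrt2\,b$. Then $-\Delta b=2b$, which is impossible for $b\in L^2\setminus\{0\}$.
\end{proof}

\section{Charges which carry a minimizer}\label{sec:gaps}

\begin{proof}[Proof of Theorem \ref{Th:main2}]
Put $s:=|Q_2|+\dots+|Q_k|$ and $Q_i:=0$ for $i>k$. By \eqref{eq:law} and \eqref{eq:split},
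\begin{equation}\label{eq:sum}
\sum_i|Q_i|^{3/4}\le C|Q|^{3/4}.
\end{equation}
Suppose that $s\to\infty$ along a sequence of decompositions. Then $|Q|\to\infty$ by \eqref{eq:sum}, and we may assume $Q>0$. Since $|Q_i|$ is nonincreasing in $i$, \eqref{eq:sum} implies $|Q_i|/Q\le Ci^{-4/3}$. Along a subsequence, $Q_i/Q\to t_i$ for every $i$, and dominated convergence gives
$$
\sum_it_i=1,\qquad\frac sQ\to\sum_{i\ge2}|t_i|.
$$
We divide the inequality in \eqref{eq:split} by $Q^{3/4}$. Theorem \ref{Th:main1}(a) and Fatou's lemma show that $\sum_i|t_i|^{3/4}\le1$. These relations force $t_1=1$ and $t_i=0$ for $i\ge2$. Thus $Q_1/Q\to1$ and $s/Q\to0$.

As $|Q-Q_1|\le s$, we now deduce from \eqref{eq:law}, \eqref{eq:split} and Theorem \ref{Th:main3} that
$$
cs^{3/4}\le\sum_{i\ge2}E_{Q_i}\le E_Q-E_{Q_1}\le C\big(s^{1/2}+Q^{-1/4}s\big)=Cs^{3/4}\big(s^{-1/4}+(s/Q)^{1/4}\big).
$$
The last bracket tends to $0$, a contradiction.
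\end{proof}

\appendix

\section{Extension lemmas}

We use the following standard fact.

\medskip
\noindent$(*)$ {\em If $1\le k\le m$, then every $M$-Lipschitz map $\partial[0,1]^k\to S^m$ has a Lipschitz extension $[0,1]^k\to S^m$ whose constant depends only on $M$ and $m$.}
\medskip

Indeed, the image is covered by $O(r^{1-k})$ balls of radius $r$, so it omits a cap whose radius depends only on $M$ and $m$. Stereographic projection takes the complement of this cap onto a Euclidean ball, where Kirszbraun's theorem applies.

\begin{Lem}\label{lem:loop}
Let $\gamma\in H^1(\R/l\Z,S^2)$, where $l\ge1$. There is $\hat\gamma\in H^1(\R/l\Z\times[0,1],S^2)$ such that $\hat\gamma(\cdot,0)=\nn$, $\hat\gamma(\cdot,1)=\gamma$ and
$$
|\partial_s\hat\gamma(s,r)|\le C(1+|\gamma'(s)|),\qquad|\partial_r\hat\gamma(s,r)|\le C.
$$
\end{Lem}

\begin{proof}
Let $\sigma(s):=\int_0^s(1+|\gamma'|)$. Then $\gamma=\gamma_1\circ\sigma$, where $\gamma_1$ is $1$-Lipschitz on a circle $\Sigma$ of length at least $1$. Cut $\Sigma\times[0,1]$ into rectangles of width between $1/2$ and $1$. Prescribe the values $\nn$ and $\gamma_1$ on the two boundary circles. Applying $(*)$ first to the cuts and then to the rectangles, we get a $C$-Lipschitz map $G$ into $S^2$. Take $\hat\gamma(s,r):=G(\sigma(s),r)$.
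\end{proof}

\begin{Lem}\label{lem:section}
Let $a$ be a smooth vector field with compact support and $|\curl a|\le M$. Let $W$ be a union of closed unit lattice cubes, and let $F:W\to S^3$ be Lipschitz with $|2\nabla F-iaF|\le M$. Then $F$ has a Lipschitz extension $\R^3\to S^3$ such that $|2\nabla F-iaF|\le M'$, where $M'$ depends only on $M$.
\end{Lem}

\begin{proof}
On each unit cube write $a=2\nabla\psi+a'$ with $|a'|\le CM$. On the cube and on each of its edges and faces, the tangential parts of $2\nabla F-iaF$ and $2\nabla(e^{-i\psi}F)$ have norms which differ by at most $CM$. Define $F$ arbitrarily at the vertices outside $W$. Then extend it to the remaining edges, faces and cubes, in this order, each time applying $(*)$ with $m=3$ to $e^{-i\psi}F$.
\end{proof}

\section{Approximation lemmas}

Fix $\chi\in\mathcal C_0^\infty(\R^3,[0,1])$ with $\chi=1$ for $|x|\le1$ and $\chi=0$ for $|x|\ge2$, and put $\chi_R:=\chi(\cdot/R)$.

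\begin{Lem}\label{lem:density}
If $b\in\cV$, then $|\nabla\chi_R||A_b|\to0$ in $L^1\cap L^2$ as $R\to\infty$. The fields $\curl A$ with $A\in\mathcal C_0^\infty(\R^3,\R^3)$ are dense in $\cV$ for the norm of $L^1\cap L^2$.
\end{Lem}

\begin{proof}
Convergence in $L^2$ is clear from \eqref{eq:A}. Let $k(x):=-x/(4\pi|x|^3)$. Since $\int b\,dy=0$, we have $A_b(x)=\int(k(x-y)-k(x))\times b(y)\,dy$. Therefore
$$
\frac1R\int_{R<|x|<2R}|A_b|\,dx\le\int_{\R^3}|b(y)|\int_{1<|x|<2}|k(x-y/R)-k(x)|\,dx\,dy\to0
$$
by dominated convergence. It follows that $\curl(\chi_RA_b)\to b$ in $L^1\cap L^2$, and it remains to mollify.
\end{proof}

A pattern need not be continuous. The last lemma shows that its large oscillations at small scales can be removed at no cost.

\begin{Lem}\label{lem:tame}
For every pattern $f$ on a square $D$ there are patterns $\tilde f$ and $g$ on $D$ such that $g$ is smooth and equals $\nn$ near $\partial D$, and
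$$
|\tilde f-g|\le1/2,\qquad t(g)=t(\tilde f)=t(f),\qquad\cE(\tilde f)\le\cE(f).
$$
\end{Lem}

\begin{proof}
Recall from \cite{BC} that if two $H^1$-maps from a square into $S^2$ have the same trace, then the integrals of their Jacobians differ by an integer multiple of $4\pi$.

Extend $f$ by $\nn$ to $\R^2$ and let $r_0:=1/100$. Let $\psi$ be equal to $|\nabla f|$ where $|\nabla f|>M$ and to $0$ elsewhere, with $M$ so large that $4|\psi|_2<r_0/2$. Averaging over translations, we find a square grid $\Sigma$ of mesh $r$ on which the trace of $f$ is continuous and locally of class $H^1$, and such that $r\int_\Sigma\psi^2\,ds\le4|\psi|_2^2$. If $r$ is small, then every square $P$ of the grid satisfies
$$
\int_{\partial P}|\nabla f|\,ds\le4rM+4|\psi|_2<r_0,\qquad\int_P|J_f|\,dx<2\pi.
$$
So $f(\partial P)$ lies in the cap of radius $r_0$ centered at the value $y_P$ of $f$ at a vertex of $P$. If $P\not\subset\overline D$, we take a vertex outside $\overline D$, so that $y_P=\nn$.

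In geodesic polar coordinates around $y_P$, the map
$$
\pi_P(\varrho,\vartheta):=(\min\{\varrho,r_0,\pi-\varrho\},\vartheta)
$$
is a $1$-Lipschitz retraction of $S^2$ onto this cap. Put $\tilde f:=\pi_P\circ f$ in each $P$. Then $\tilde f=f$ on $\Sigma$ and outside $D$, $|\nabla\tilde f|\le|\nabla f|$ and $|J_{\tilde f}|\le|J_f|$. The integrals of $J_{\tilde f}$ and $J_f$ over $P$ differ by less than $4\pi$, hence they are equal.

The values of $\tilde f$ at any two points at distance less than $r$ differ by at most $4r_0$. Let $\omega\in\mathcal C_0^\infty(D,[0,1])$ be equal to $1$ at distance at least $r/2$ from $\partial D$, and let $\phi_r$ be a planar mollifier of radius $r$. Then $z:=\omega(\tilde f*\phi_r)+(1-\omega)\nn$ satisfies $|z-\tilde f|\le4r_0$, and we take $g:=z/|z|$. The normalized linear homotopy from $g$ to $\tilde f$ is continuous in $H^1$, so $t(g)=t(\tilde f)$.
\end{proof}

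\end{document}
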